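\documentclass{amsproc}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Olsen's Problem]{Lifting Norms of Polynomials from Calkin Algebras:
A Solution of Olsen's Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer two questions of C. L. Olsen from the 1970s. If $T\in B(H)$ and $p$
is a polynomial, then there is a compact operator $K$ such that $\|p(T+K)\|$
equals the essential norm of $p(T)$. The same holds for every closed ideal of
$B(H)$, on a Hilbert space of any dimension. On the other hand, it can happen
that no compact $K$ works for two given polynomials at once.
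\end{abstract}
\maketitle

Let $H$ be a Hilbert space and let $m$ be a cardinal with
$\aleph_0\le m\le\dim H$. Write $\mathcal K_m(H)$ for the norm closure of the
set of operators whose closed range has dimension less than $m$. Every nonzero
proper closed ideal of $B(H)$ has this form, and $\mathcal K_{\aleph_0}(H)$
consists of the compact operators. Let $\pi$ be the quotient map onto
$\mathcal C_m(H)=B(H)/\mathcal K_m(H)$. We call $T$ a \emph{lift} of $\pi(T)$.

Which properties of $t\in\mathcal C_m(H)$ can be retained by a lift? Call $m$
\emph{countably cofinal} if it is the supremum of a sequence of smaller
cardinals. For all other $m$, D. Hadwin \cite[Thm. 4.11]{H} lifted the whole
algebra $C^*(1,t)$ by a $*$-homomorphism. For countably cofinal $m$, each
property poses its own problem. Normality lifts up to an index obstruction when
$m=\aleph_0$ \cite{BDF}. Y. Zhang, D. Hadwin and Y. Chen \cite{ZHC} deduced from
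the inequality of \cite{KS} that it always lifts when $m>\aleph_0$.

We study a problem of this kind that makes sense for every $t$. C. L. Olsen
\cite{O1} proved, for the compact operators, that if $p$ is a polynomial and
$p(t)=0$, then $t$ has a lift with $p(T)=0$. Every lift satisfies
$\|p(T)\|\ge\|p(t)\|$, and her theorem led to two questions, known as
\emph{Olsen's problem} (see \cite{OP}, \cite{O2}, \cite{M}, \cite{LS}).
\begin{enumerate}
\item[(A)] Given $t$ and $p$, is there a lift $T$ with $\|p(T)\|=\|p(t)\|$?
\item[(B)] Given $t$, is there one lift that works for all $p$?
\end{enumerate}
Positive answers are known for linear polynomials \cite{CSSW}, for a monomial
\cite{AP}, \cite{M}, and for various special classes of operators \cite{OP},
\cite{O2}, \cite{SW}. The closest earlier work is that of T. Loring and
T. Shulman \cite{LS}, who used similarities to answer (A) for a generic set of
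operators. As far as we know, both questions have remained open, even for the
classical Calkin algebra.

We prove that the answer to (A) is yes for all $t$, $p$ and $m$
(Theorem~\ref{main}). We also prove that the answer to (B) in the classical
Calkin algebra is no, already for two polynomials (Theorem~\ref{two}).

To prove (A) we normalize $\|p(t)\|=1$ and reach $t$ by a path $t_s$ with
$\|p(t_s)\|<1$. The difficulty comes from the critical points of $p$ on the
curve $|p|=1$, where a first-order perturbation may be unable to lower the
norm. At such a point we adjoin to $t$ a direct summand that carries the other
local branches of $p^{-1}$. Coupling $t$ to this summand lowers the norm at
second order. The summand is then placed close to a representation of
$C^*(1,t)$, and that representation is absorbed by D. Voiculescu's theorem
\cite{V}, which we use in the following form.
\begin{enumerate}
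\item[(\#)] If $S$ acts on a separable space and $\sigma$ is a representation
of $C^*(1,S)$ on a separable space that annihilates the compact operators in
$C^*(1,S)$, then $S\oplus\sigma(S)$ is unitarily equivalent to $S+K$ for some
compact $K$ of arbitrarily small norm.
\end{enumerate}

Representations are unital and paths are norm continuous. If $G$ is positive and
invertible, put $\|x\|_G=\|G^{1/2}xG^{-1/2}\|$. Thus $\|x\|_G\le r$ exactly when
$x^*Gx\le r^2G$. Fix a nonconstant polynomial $p$ and a zero $\lambda_0$ of $p$.

The first paragraph of the next proof is a similarity argument of the kind used
in \cite{LS}. The second uses quasicentral approximate units \cite{A} in the
manner of \cite{CH}.

\begin{lemma}\label{path}
Suppose $(t_s)_{0\le s\le1}$ is a path in $\mathcal C_m(H)$ and $\|p(t_s)\|<1$
for $s>0$. Then $t_0$ has a lift $T$ with $\|p(T)\|\le1$.
\end{lemma}

\begin{proof}
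Call $T$ \emph{strict} if $\|p(T)\|<1$. We first find a strict lift of $t_1$.
Let $S$ be any lift and let $\|p(t_1)\|<\rho<1$. If $m>\aleph_0$, the spectral
subspace of $|p(S)|$ for $[\rho,\infty)$ lies in a reducing subspace for $S$ of
dimension less than $m$, and we replace $S$ by $\lambda_0$ on that subspace. If
$m=\aleph_0$, the part of the spectrum of $p(S)$ outside the open unit disk has
a Riesz idempotent $E$ of finite rank. After replacing $S$ by
$S(1-E)+\lambda_0E$, the operator $A=p(S)$ has spectral radius less than $1$. Put
\[
K=(A^*A-\rho^2)_+,\qquad G=1+\sum_{j\ge0}A^{*j}KA^j .
\]
Then $G-1$ is compact and $G-A^*GA=1-A^*A+K\ge1-\rho^2$. Hence
$G^{1/2}SG^{-1/2}$ is a strict lift.

Now let $0<s'<s$ and let $T$ be a strict lift of $t_s$. Lift the part of the
path from $t_s$ to $t_{s'}$ to a path $X:[0,1]\to B(H)$ with $X(0)=T$. Let
$\mathcal D$ be the unital C*-algebra generated by its range, and let $(e_j)$ be
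an approximate unit for $\mathcal J=\mathcal D\cap\mathcal K_m(H)$ that is
quasicentral in $\mathcal D$. The rule $f\otimes x\mapsto(f(1-e_j)x)_j$ defines a
$*$-homomorphism
\[
\Theta:C([0,1],\mathcal D)\to\ell^\infty(\mathcal D)/c_0(\mathcal D)
\]
that annihilates $C_0((0,1],\mathcal J)$. Therefore
\[
\|\Theta(Y)\|\le\max\Big(\|Y(0)\|,\ \sup_r\|\pi(Y(r))\|\Big).
\]
Also, $\Theta(Y)-Y(1)$ lies in $\ell^\infty(\mathcal J)/c_0(\mathcal J)$, since
this holds for elementary tensors. So $\Theta(X)$ is represented by a sequence
of lifts of $t_{s'}$. Apply the inequality to $Y=p(X)$ and to $Y=X-T$. For each
$\delta>0$ we obtain a strict lift $T'$ of $t_{s'}$ with
\[
\|T'-T\|\le\delta+\sup_{s'\le r\le s}\|t_r-t_s\|.
\]

Choose $s_j$ decreasing to $0$ so that $\|t_s-t_0\|\le2^{-j}$ for $s\le s_j$. We
get strict lifts $T_j$ of $t_{s_j}$ with $\|T_{j+1}-T_j\|\le3\cdot2^{-j}$. Their
limit is the required lift.
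\end{proof}

Let $b$ be the monic polynomial whose zeros are simple and are the nonzero
critical values of $p$. Let $k=\deg b$, and let $W$ be the set of zeros of $b$
on the unit circle. The polynomial $b^{\sharp}(w)=w^k\overline{b(1/\bar w)}$
vanishes on $W$. Note that $p'$ divides $p\cdot(b\circ p)$. Write
\[
\frac{p(\lambda)-p(\mu)}{\lambda-\mu}=\sum d_{ij}\lambda^i\mu^j,\qquad
D_u(z)=\sum d_{ij}u^izu^j ,
\]
so that $p(u+\eps z)=p(u)+\eps D_u(z)+O(\eps^2)$. We have $D_u(1)=p'(u)$, and
$D_u(xzx')=xD_u(z)x'$ when $x$ and $x'$ commute with $u$.

The next lemma gives a first-order perturbation that lowers the norm away from
the critical values.

\begin{lemma}\label{first}
For each $R>0$ there are $*$-polynomials $\zeta$ and $\gamma=\gamma^*$ with the
following property. Suppose $u$ belongs to a unital C*-algebra, $\|u\|\le R$,
and $a=p(u)$ is a contraction. Put $z_0=\zeta(u)b^\sharp(a)$, $y_0=\gamma(u)$ and
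\[
\Lambda=y_0-a^*y_0a-2\re a^*D_u(z_0).
\]
Then
\[
\Lambda\ \ge\ b(a)^*b(a)+a^*b(a)b(a)^*a+(1-a^{*k}a^k).
\]
\end{lemma}

\begin{proof}
Represent $u$ on a Hilbert space. Put $B=b(a)$, $F=1-a^*a$ and
\[
\nu(\xi)^2=\sum_{j=0}^N\langle Fu^j\xi,u^j\xi\rangle ,
\]
where $N$ is large in terms of $p$. Constants $C$ depend only on $p$ and $R$.
Write $x\equiv x'$ if $x-x'$ is a finite sum of terms $x_jFu^j$, with each $x_j$
a fixed $*$-polynomial in $u$. Such a congruence may be multiplied on the left by
a $*$-polynomial in $u$ and on the right by a polynomial in $u$. We use only
finitely many congruences, so each gives $\|(x-x')\xi\|\le C\nu(\xi)$.

Since $a^{*i}a^j-a^{*(i+1)}a^{j+1}=a^{*i}Fa^j$, we have the following principle.
If $\sum c_{ij}\bar w^iw^j$ vanishes on the unit circle, then
$\sum c_{ij}a^{*i}a^j$ is a linear combination of terms $a^{*i}Fa^j$. It is
therefore congruent to $0$, and its quadratic form is bounded by $C\nu^2$. In
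particular,
\[
a^{*k}a^k\equiv1,\qquad B^*a^k\equiv b^\sharp(a),\qquad
\|b^\sharp(a)\xi\|^2\le\|B\xi\|^2+C\nu(\xi)^2 .
\]
As $b(0)\ne0$, there are polynomials $\alpha,\beta$ with
$\alpha(w)w^k+\beta(w)b(w)=1$. Then
$B^*\equiv\alpha(a)b^\sharp(a)+B^*\beta(a)B$, and so
\begin{equation}\label{adj}
\|B^*a^j\xi\|\le C\big(\|B\xi\|+\nu(\xi)\big),\qquad0\le j\le k+1 .
\end{equation}

Let $h=p\cdot(b\circ p)/p'$ and put
\[
z=-\big(\alpha(a)+Ba^{*k}\beta(a)\big)h(u)b^\sharp(a),\qquad
Q=-2\re a^*D_u(z).
\]
We have $D_u(a^{*k})a^k=\sum d_{ij}u^ia^{*k}a^ku^j\equiv p'(u)$. Hence
\[
-D_u(z)a^k=aBb^\sharp(a)+Bx,\qquad\text{where }x\equiv0 .
\]
On the unit circle, $\bar w^{k+1}w\,b(w)b^\sharp(w)=|b(w)|^2$. The principle
above and (\ref{adj}) now give
\begin{align*}
\langle Qa^k\xi,a^k\xi\rangle
&=2\re\langle a^{*(k+1)}aBb^\sharp(a)\xi,\xi\rangle
  +2\re\langle x\xi,B^*a^{k+1}\xi\rangle\\
&\ge2\|B\xi\|^2-C\nu(\xi)\big(\|B\xi\|+\nu(\xi)\big)
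 \ \ge\ \|B\xi\|^2-C'\nu(\xi)^2 .
\end{align*}
Set $y=(C'+1)\sum_{j\le N}u^{*j}u^j-\sum_{j<k}a^{*j}Qa^j$. Since $a$ commutes
with $u$,
\[
y-a^*ya+Q=(C'+1)\sum_{j\le N}u^{*j}Fu^j+a^{*k}Qa^k
\ \ge\ B^*B+\sum_{j\le N}u^{*j}Fu^j .
\]
By (\ref{adj}) and the principle, a fixed multiple of the last expression
dominates the right side of the asserted inequality. Take $z_0$ and $y_0$ to be
that multiple of $z$ and $y$.
\end{proof}

Let $u$ belong to a unital C*-algebra and let $a=p(u)$. A \emph{smoothing} of
$u$ is a triple $(z_1,z_2,x)$ in the algebra such that
\[
p(u+\eps z_1+\eps^2z_2)=a+\eps\,b(a)xb(a)+\eps^2y+O(\eps^3),
\]
where, in every representation of the algebra,
\begin{equation}\label{eigen}
y\xi=-w\xi\quad\text{whenever $w\in W$ and $a\xi=w\xi$.}
\end{equation}
The definition involves no adjoints, so smoothings are carried along by
similarities. They also pass to finite direct sums.

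\begin{lemma}\label{second}
Suppose $(u_s)_{0\le s\le1}$ is a path in a unital C*-algebra with
$\|p(u_s)\|\le1$. Suppose that, for $s>0$, $u_s$ has a smoothing that depends
continuously on $s$. Then there is a path $(t_s)_{0\le s\le 1}$ with $t_0=u_0$
and $\|p(t_s)\|<1$ for $s>0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{first} with $R>\sup\|u_s\|$. We suppress $s$ from the notation;
everything below is continuous in $s\in(0,1]$. Put $C=\|x\|+1$ and
\[
u(\eps)=u+\eps(z_1+Cz_0)+\eps^2z_2,\qquad G(\eps)=1+\eps Cy_0 .
\]
Write $p(u(\eps))=a+\eps a_1+\eps^2a_2+O(\eps^3)$, so that
$a_1=b(a)xb(a)+CD_u(z_0)$. Lemma~\ref{first} gives
$2\re a^*b(a)xb(a)\le\|x\|\Lambda$. Since $1-a^*a\ge0$, we get, for $\eps>0$,
\begin{equation}\label{expand}
G(\eps)-p(u(\eps))^*G(\eps)p(u(\eps))\ \ge\ \eps\Lambda+\eps^2\Pi-O(\eps^3),
\end{equation}
where $\Pi=-a_1^*a_1-2C\re a^*y_0a_1-2\re a^*a_2$.

We claim that $\varphi(\Pi)=2$ for every state $\varphi$ with
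$\varphi(\Lambda)=0$. Pass to the GNS representation, with cyclic vector $\xi$.
By Lemma~\ref{first}, $b(a)\xi=0$ and $(1-a^*a)a^j\xi=0$ for $j<k$. So the span
of the vectors $a^j\xi$, $j<k$, is invariant under $a$, and $a$ is unitary on
it. Hence $\xi$ belongs to
\[
E=\bigoplus_{w\in W}\ker(a-w).
\]
Since $a$ is a contraction, $\ker(a-w)=\ker(a^*-\bar w)$ for $w\in W$, and
therefore $E$ reduces $u$. It follows that $E$ reduces $z_0$ and that $z_0$
vanishes on $E$. Thus $a_1\xi=0$. Moreover, $a_2-y$ is a linear combination of
words $u^iz'u^jz''u^l$ in which $z'$ or $z''$ equals $z_0$, and the compression
of such a word to $E$ is zero. By (\ref{eigen}),
\[
\varphi(\Pi)=-2\re\langle y\xi,a\xi\rangle=2\|a\xi\|^2=2 .
\]

Let $I\subset(0,1]$ be a compact interval. The product of $I$ and the state
space is compact and $\Lambda\ge0$, so the claim gives a constant $C_I$ with
$C_I\Lambda+\Pi\ge1$ on $I$. By (\ref{expand}), $\|p(u(\eps))\|_{G(\eps)}<1$ for
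all small $\eps>0$, uniformly on $I$. We can therefore choose a continuous
function $\eps(s)>0$ on $(0,1]$ for which this inequality holds and
$\|u(\eps)-u\|+\|G(\eps)-1\|\le s/2$. Put
$t_s=G(\eps)^{1/2}u(\eps)G(\eps)^{-1/2}$.
\end{proof}

It remains to construct smoothings. Let $\Omega=\{z:|p(z)|\le1\}$. For
$c\in\mathbb C$, let $n_c$ be the order of $c$ as a zero of $p-p(c)$. Call $c$ a
\emph{node} if $p(c)\in W$. Near a node $c$ there is a holomorphic coordinate
$v_c$, with $v_c(c)=0$, such that $p=p(c)(1-v_c^{n_c})$. Its inverse $\theta_c$
is defined near $0$ and satisfies
\begin{equation}\label{theta}
p(\theta_c(\lambda))=p(c)(1-\lambda^{n_c}).
\end{equation}
We need a small function on all of $\Omega$ that can play the role of $v_c$.

\begin{lemma}\label{shrink}
Suppose $t$ belongs to a unital C*-algebra, $\|p(t)\|\le1$, $c$ is a node, and
$n=n_c$. There are a positive invertible $G\in C^*(1,t)$ and, for all small
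$\eta>0$, functions $g=g_\eta$, holomorphic near $\Omega$ and continuous in
$\eta$, such that
\begin{enumerate}
\item $g-v_c$ vanishes to order at least $2n$ at $c$, $g$ has no zero in
$\Omega\setminus\{c\}$, and $|g|\le\eta$ on $\Omega$;
\item $\|g(t)^n\|_G\le\eta^n$ and $\|1-g(t)^n\|_G\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Multiplying $p$ by a unimodular constant, we assume $p(c)=1$. For $R\ge1$
define a rational function $\psi$ by
\[
\psi(\lambda)=\frac{\tau'-1}{\tau'+1},\qquad
\tau'=\tau+\frac{R^2}{\tau+R},\qquad\tau=\frac{1+\lambda}{1-\lambda}.
\]
Then $\psi(\lambda)-\lambda$ vanishes to order $3$ at $1$. (By \cite{BK}, no
self-map of the disk other than the identity does better.) Suppose
$\re\tau\ge0$. Then $\re\tau'\ge R^3/|\tau+R|^2$. Considering $|\tau|\le2R$ and
$|\tau|\ge2R$ separately gives $|\tau'|\ge R/9$. Also $|\tau+R|\le R|\tau+1|$ and
$|\tau'+1|\le2R|\tau+1|$. Since $1-|\psi|^2=4\re\tau'/|\tau'+1|^2$, we obtain
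\[
|1-\psi(\lambda)|\le\frac{18}R,\qquad
|\psi(\lambda)|^2+\kappa|1-\lambda|^4\le1\qquad(|\lambda|\le1),
\]
where $\kappa=1/(16R)$.

Let $a$ be any contraction and let $0<\delta\le1$. Put
\[
A=\psi(a)\oplus(1-\delta)\psi(a),\qquad d=(1-a)^2\oplus(1-a)^2,\qquad F=1-A^*A .
\]
A unitary dilation of $a$ shows that $\kappa d^*d\le F$ and
$\kappa dd^*\le1-AA^*$. The second inequality gives
$\kappa A^*dd^*A\le A^*(1-AA^*)A\le F$. As $\|d\|\le4$, it follows that
\begin{equation}\label{slack}
(A+dxd)^*(A+dxd)\le A^*A+\frac{2\|x\|+16\|x\|^2}{\kappa}F\le1-\tfrac12F
\end{equation}
whenever $\|x\|\le\kappa/8$.

Choose a polynomial $e$ such that $(z-c)^{4n}$ divides $e$ and
$(1-p)^4/(z-c)^{4n}$ divides $1-e$. Write $e(1-e)=(1-p)^4h$ and put
\[
f=(\psi\circ p)(1-\delta e),\qquad V=\begin{pmatrix}1-e\\e\end{pmatrix},\qquad
x=\delta\,(\psi\circ p)\,h\begin{pmatrix}-1&-1\\1&1\end{pmatrix}.
\]
A direct computation gives
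\[
Vf=\big[(\psi\circ p)\diag(1,1-\delta)+(1-p)^2x(1-p)^2\big]V .
\]
Take $\delta=\delta_0/R$, with $\delta_0>0$ independent of $R$ and so small that
$x(t)$, and $x(z)$ for $z\in\Omega$, have norm at most $\kappa/8$. The element
$G=V(t)^*V(t)\ge1/2$ does not depend on $R$. By (\ref{slack}) with $a=p(t)$, we
have $\|f(t)\|_G\le1$. By (\ref{slack}) with the scalar $a=p(z)$, we have
$|f(z)|<1$ when $z\in\Omega$ and $p(z)\ne1$. At the zeros of $1-p$ other than
$c$, we have $f=1-\delta$. Finally, $\|1-f(t)\|_G$ and $\sup_\Omega|1-f|$ are
$O(1/R)$, so both are at most $\eta^n$ if $R$ is a suitable constant times
$\eta^{-n}$.

The function $(1-f)-v_c^n=p-f$ vanishes to order at least $3n$ at $c$. Hence
$(1-f)/(z-c)^n$ is holomorphic and has no zeros on a neighborhood
$\{|p|<1+\delta'\}$ of $\Omega$. The components of this neighborhood are simply
connected, by the maximum principle. So $1-f=g^n$, where $g$ is holomorphic,
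$g'(c)=v_c'(c)$, and the branches are chosen continuously in $\eta$. Near $c$ we
have $g/v_c=1+O((z-c)^{2n})$.
\end{proof}

For operators $A$ and $B$, write $A\rightsquigarrow B$ if there is a path
$(S_s)_{0<s\le1}$ of invertible operators with $S_sAS_s^{-1}\to B$ as $s\to0$.
This relation is preserved by similarities, finite direct sums and ampliations.
It is transitive, because the first of two paths can be run as fast as we like.
Let $J_n$ be the nilpotent $n\times n$ Jordan block.

The next lemma says that each node either is harmless or leaves room for a new
summand. Its proof adapts two familiar algebraic devices: D. G. Higman's
averaging criterion for projective modules, and the degeneration of Jordan forms
along the dominance order \cite{G}.

\begin{lemma}\label{room}
Suppose $t$ belongs to a unital C*-algebra, $\|p(t)\|\le1$, $c$ is a node, and
$n=n_c$. Then at least one of the following holds.
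\begin{enumerate}
\item There is a $z_c\in C^*(1,t)$ such that, in every representation,
$D_t(z_c)\xi=\xi$ whenever $(t-c)^n\xi=0$.
\item $n\ge2$, and there is a representation $\sigma_c$ of $C^*(1,t)$ on a
separable space such that $c\oplus N_c\rightsquigarrow\sigma_c(t)$. Here $c$ acts
on $\mathbb C$, and $N_c$ is a direct sum of matrices $\theta_{c'}(J_{n_{c'}})$
with $p(c')=p(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $w=p(c)$ and $q=(p-w)/(z-c)$. Let $N$ be the image of $t$ in the quotient of
$C^*(1,t)$ by the closed ideal generated by $p(t)-w$. Let
\[
\Delta=(N-c)^*(N-c)+q(N)q(N)^* .
\]
The two summands have product zero.

Suppose $\Delta$ is invertible; this includes the case of a zero quotient. With
$h=q(N)^*\Delta^{-1}$ we have $1-q(N)h=\Delta^{-1}(N-c)^*(N-c)$. The element
$\Gamma=D_N(h)$ commutes with $N$, since $N\Gamma-\Gamma N=p(N)h-hp(N)=0$.
Because $\sum d_{ij}\lambda^ic^j=q(\lambda)$, we have $1-\Gamma=x(N-c)$ for some
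$x$. As $1-\Gamma$ commutes with $N$, induction gives
$(1-\Gamma)^n=x^n(N-c)^n$. Therefore
\[
D_N\Big(h\sum_{j<n}(1-\Gamma)^j\Big)=1-x^n(N-c)^n .
\]
Let $z_c$ be a preimage of $h\sum_{j<n}(1-\Gamma)^j$. In any representation,
$\ker(t-c)^n$ lies in $\ker(p(t)-w)$. The latter space reduces $t$, and on it the
representation factors through our quotient. This proves (1).

Suppose $\Delta$ is not invertible. Pass to the GNS representation of a state
that vanishes on $\Delta$. We get a unit vector $\xi$ with
$(N-c)\xi=0=q(N)^*\xi$. The operator $N$ is similar to the direct sum of its
restrictions $c'+M$ to the spaces $\ker(N-c')^{n_{c'}}$, where $p(c')=w$.

Fix $c'$ and put $L_j=\ker M^j\ominus\ker M^{j-1}$. Then $M$ is strictly upper
triangular, and its entries $M_j:L_{j+1}\to L_j$ are injective. So
$M_j=V_j|M_j|$ with $V_j$ an isometry. Put $V=\sum V_j$ and
$K_j=L_j\ominus V_jL_{j+1}$. The space is the orthogonal sum of the $V^iK_j$,
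$0\le i<j$, and $V$ is the direct sum of the blocks $J_j$ with multiplicities
$\dim K_j$. For $s>0$ define
\[
S_sV^i\xi'=(M+sV)^i\xi'\qquad(\xi'\in K_j,\ 0\le i<j).
\]
Then $S_sV=(M+sV)S_s$. The operator $S_s$ is upper triangular, and its diagonal
entries satisfy $S^{(j)}=1_{K_j}\oplus V_j(|M_j|+s)S^{(j+1)}V_j^*$. By downward
induction they are invertible. Hence $V\rightsquigarrow M$.

When $c'=c$, some $K_j$ with $j<n$ is nonzero. Otherwise the range of $M^{n-1}$
would be dense in $\ker M$. But that range lies in the range of $q(N)$, which is
orthogonal to $\xi\in\ker M$. In particular, $n\ge2$.

Let $\sigma_c$ be the infinite ampliation of our representation, so that each
block that occurs does so infinitely often. For $1\le i\le j$, the module
$\mathbb C[z]/(z^{i-1})\oplus\mathbb C[z]/(z^{j+1})$ has a cyclic submodule of
dimension $i$, generated by $(1,z^{j+1-i})$, with cyclic quotient of dimension
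$j$. Scaling the off-diagonal corner to zero shows that
\[
J_{i-1}\oplus J_{j+1}\rightsquigarrow J_i\oplus J_j .
\]
So, on the left of $\rightsquigarrow$, we may replace two blocks at $c'$ of sizes
$i\le j<n_{c'}$ by blocks of sizes $i-1$ and $j+1$, and we may do this to
infinitely many identical pairs at once. Applying this finitely often with
$i=j$, we obtain infinitely many blocks of size $1$ at $c$. Set one of them
aside. For each $c'$ and each $i<n_{c'}$, arrange the remaining blocks of size
$i$ at $c'$ in groups of $n_{c'}$. Within each group, make replacements until at
most one size lies strictly between $0$ and $n_{c'}$. The process stops because
the sum of the squares of the sizes increases. The total size is divisible by
$n_{c'}$, so only blocks of size $n_{c'}$ remain. Since $c'+J_{n_{c'}}$ is
similar to $\theta_{c'}(J_{n_{c'}})$, this proves (2).
\end{proof}

We can now answer question (A).

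\begin{theorem}\label{main}
Suppose $\aleph_0\le m\le\dim H$, $t\in\mathcal C_m(H)$, and $p$ is a
polynomial. Then there is a $T\in B(H)$ such that $\pi(T)=t$ and
$\|p(T)\|=\|p(t)\|$.
\end{theorem}

\begin{proof}
We may assume that $p$ is not constant. Let $S$ be a lift of $t$.

\emph{Step 1: reductions.} If $p(t)=0$, the triangularization argument of
\cite{O1} applies. Write $p=(z-c)q$, and let $E$ be the spectral projection of
$q(S)q(S)^*-(S-c)^*(S-c)$ for $(0,\infty)$. Then $(t-c)\pi(E)=0$ and
$\pi(1-E)q(t)=0$. So $t$ is upper triangular, its first diagonal entry is $c$,
and $q$ annihilates the second. By induction on the degree, the second entry has
a lift $T'$ with $q(T')=0$. Any upper triangular lift of $t$ with diagonal
$(c,T')$ is annihilated by $p$.

We may now assume $\|p(t)\|=1$, and we need a lift with $\|p(T)\|\le1$. The
operator $(|p(S)|-1)_+$ belongs to $\mathcal K_m(H)$. If $m$ is not countably
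cofinal, its range lies in a reducing subspace for $S$ of dimension less than
$m$, and we replace $S$ by $\lambda_0$ there. Otherwise its range lies in a
reducing subspace of dimension $m$, and $p(S)$ is a contraction on the
complement. So we may assume that $m$ is countably cofinal and $\dim H=m$.

\emph{Step 2: absorption.} Call a node \emph{regular} if Lemma~\ref{room}(1)
holds and \emph{singular} otherwise. For singular $c$, put $H_c=H^{n_c-1}$. We
claim that $t$ is spatially unitarily equivalent to
\[
u_0=t\oplus\bigoplus_{c\text{ singular}}\pi\big(1_{H_c}\otimes\sigma_c(t)\big).
\]
For $m=\aleph_0$ this is (\#). Let $m>\aleph_0$. On the complement of a reducing
subspace of dimension less than $m$, each $x\in C^*(1,S)$ has norm at least
$\|\pi(x)\|$ modulo the compact operators. As $C^*(1,S)$ is separable, this
complement contains a separable reducing subspace with the same property. So a
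maximal orthogonal family of such separable subspaces has $m$ members. Partition
the family into a sequence of subfamilies of cardinality less than $m$. On each
member of the $j$th subfamily apply (\#) to $\bigoplus_c\sigma_c\circ\pi$, with
an error of norm less than $1/j$. The direct sum of the errors belongs to
$\mathcal K_m(H)$, which proves the claim.

By Lemmas \ref{path} and \ref{second}, it suffices to extend $u_0$ to a path
$(u_s)$ with $\|p(u_s)\|\le1$ that has continuous smoothings for $s>0$.

\emph{Step 3: a matrix model.} Fix a singular node $c$, and put $n=n_c$,
$w=p(c)$. Let $\omega$ be a primitive $n$th root of unity. Let $P(\lambda,\eps)$
be the sum of $\diag(\lambda,\omega\lambda,\dots,\omega^{n-1}\lambda)$ and the
weighted cyclic shift
\[
\delta_0\mapsto\eps\delta_1,\qquad
\delta_j\mapsto\delta_{j+1}\quad(1\le j\le n-2),\qquad
\delta_{n-1}\mapsto\eps\delta_0
\]
on $\mathbb C^n$. Its characteristic polynomial is $z^n-\lambda^n-\eps^2$, so
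$P(\lambda,\eps)^n=\lambda^n+\eps^2$. We have
$P(\lambda,0)=\lambda\oplus P_c(\lambda)$, where $P_c(\lambda)$ has size $n-1$
and $P_c(\lambda)^n=\lambda^n$. For small $\lambda$ and $\eps$, expand
\[
\theta_c(P(\lambda,\eps))=\big[\theta_c(\lambda)\oplus\theta_c(P_c(\lambda))\big]
+\eps M_{c,1}(\lambda)+\eps^2M_{c,2}(\lambda)+O(\eps^3).
\]
By (\ref{theta}),
\begin{equation}\label{model}
p\big(\theta_c(P(\lambda,\eps))\big)=w(1-\lambda^n)-w\eps^2 .
\end{equation}

We also need to deform $N_c$. Putting $\lambda$ in the corner of a block
$J_{n_{c'}}$ gives a weighted cyclic shift whose $n_{c'}$th power is $\lambda$.
Apply $\theta_{c'}$ and take the direct sum over the blocks of $N_c$. We get an
operator function $\Phi_c$, holomorphic near $0$, with
\begin{equation}\label{free}
\Phi_c(0)=N_c,\qquad p(\Phi_c(\lambda))=w(1-\lambda).
\end{equation}
If $\Phi_c(\lambda)=\sum\lambda^j\Phi_{c,j}$ and $A$ is an operator of small
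norm, we write $\Phi_c(A)=\sum A^j\otimes\Phi_{c,j}$.

\emph{Step 4: the path.} Let $g_c=g_\eta$ and $G$ be given by
Lemma~\ref{shrink}. In $\mathcal C_m(H_c)=M_{n-1}(\mathcal C_m(H))$ put
\[
r_1=G^{1/2}P_c(g_c(t))G^{-1/2},\qquad
G_1=\sum_{j<n}\eta^{-2j}r_1^{*j}r_1^j,\qquad r=G_1^{1/2}r_1G_1^{-1/2}.
\]
We know that $\|r_1^n\|\le\eta^n$ and $\|1-r_1^n\|\le1$. The first inequality
gives $r_1^*G_1r_1\le\eta^2G_1$. The second gives $\|1-r_1^n\|_{G_1}\le1$,
because $1-r_1^n$ commutes with $r_1$. Thus
\[
\|r\|\le\eta,\qquad\|1-r^n\|\le1 .
\]

There is a lift $A_c\in B(H_c)$ of $r^n$, continuous in $\eta$, with
\[
\|A_c\|\le2\eta^n,\qquad\|1-A_c\|\le1 .
\]
Indeed, contractions lift from quotients of C*-algebras, so on a compact
interval of values of $\eta$ there is a continuous lift $A$ with $\|1-A\|\le1$.
Then $(1-E)A(1-E)$ satisfies both inequalities if $E$ is a sufficiently large
projection of rank less than $m$. The inequalities are convex, so these local
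choices can be combined by a partition of unity.

Let $S_s(c\oplus N_c)S_s^{-1}\to\sigma_c(t)$ as in Lemma~\ref{room}(2), and put
\[
X_{c,s}=\pi(1\otimes S_s)\,\big[\theta_c(r)\oplus\pi(\Phi_c(A_c))\big]\,
\pi(1\otimes S_s)^{-1}.
\]
By (\ref{theta}) and (\ref{free}), the value of $p$ at the bracket is
$w\,\pi((1-A_c)\otimes1)$. Conjugation by $1\otimes S_s$ does not change this
expression. Hence $\|p(X_{c,s})\|\le1$, however badly conditioned $S_s$ may be.
As $\eta\to0$, the bracket tends to $\pi(1\otimes(c\oplus N_c))$. We can
therefore choose a continuous function $\eta=\eta(s)>0$, as small as we like, so
that $X_{c,s}\to\pi(1\otimes\sigma_c(t))$ as $s\to0$. Then
\[
u_s=t\oplus\bigoplus_{c\text{ singular}}X_{c,s}
\]
tends to $u_0$, and $\|p(u_s)\|\le1$.

\emph{Step 5: the smoothings.} Define a holomorphic matrix function near
$\Omega$ by
\[
U(z)=z\oplus\bigoplus_{c\text{ singular}}\theta_c\big(P_c(g_c(z))\big).
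\]
We refer to its summands as the first coordinate and the $c$-blocks. The element
$u_s$ is similar, continuously in $s$, to
$U(t)\oplus\bigoplus_c\pi(\Phi_c(A_c))$. So it suffices to smooth these summands.

By (\ref{free}), $p(\Phi_c(A_c+\eps^2))=p(\Phi_c(A_c))-p(c)\eps^2$. As $\eta$ is
small, no point of $W$ other than $p(c)$ lies in the spectrum of
$p(\Phi_c(A_c))$. Hence $(0,\pi(\Phi_c'(A_c)),0)$ is a smoothing of
$\pi(\Phi_c(A_c))$.

We turn to $U(t)$. For each node $c$, choose a polynomial $e_c$ that is
congruent to $1$ modulo $(z-c)^{2n_c}$, and to $0$ modulo $(z-c')^{2n_{c'}}$ for
every other zero $c'$ of $b\circ p$. For $i=1,2$ put
\[
Z_i=\sum_{c\text{ singular}}e_c\cdot(M_{c,i}\circ g_c),
\]
where $M_{c,i}$ acts on the first coordinate and the $c$-block. Write
\[
p(U+\eps Z_1+\eps^2Z_2)=p(U)+\eps Y_1+\eps^2Y_2+O(\eps^3).
\]
Let $c\in\Omega$ be a zero of $b\circ p$, and compute with germs at $c$ modulo
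$(z-c)^{2n_c}$. If $c$ is not a singular node, then $Z_1\equiv Z_2\equiv0$, so
$Y_1\equiv Y_2\equiv0$. If $c$ is a singular node, then
$z\equiv\theta_c(g_c(z))$ by Lemma~\ref{shrink}(1). Up to terms of order
$\eps^3$, the matrix $U+\eps Z_1+\eps^2Z_2$ is then congruent to the direct sum
of $\theta_c(P(g_c,\eps))$ and the other blocks of $U$. By (\ref{model}),
\begin{equation}\label{jets}
Y_1\equiv0,\qquad Y_2\equiv-p(c)E_c ,
\end{equation}
where $E_c$ is the projection onto the first coordinate and the $c$-block.

In particular, $(b\circ p)^2$ divides $Y_1$ near $\Omega$. The matrix $p(U)$ is
diagonal, with entries $p$ and $f_c=p(c)(1-g_c^{n_c})$. By Lemma~\ref{shrink}(1),
for small $\eta$ the only zero of $b\circ f_c$ in $\Omega$ is $c$, and its order
is $n_c$. So each diagonal entry of $b(p(U))$ divides $b\circ p$. Therefore
\[
Y_1=b(p(U))\,X\,b(p(U))
\]
with $X$ holomorphic near $\Omega$.

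Let $z_1=Z_1(t)$ and $x=X(t)$. Let $z_2$ be obtained from $Z_2(t)$ by
subtracting $\sum_{c\text{ regular}}p(c)z_ce_c(t)$ from its first diagonal entry.
The coefficient $y$ of $\eps^2$ in $p(U(t)+\eps z_1+\eps^2z_2)$ is then obtained
from $Y_2(t)$ by subtracting $\sum_{c\text{ regular}}p(c)D_t(z_c)e_c(t)$ from the
same entry.

To check (\ref{eigen}), suppose that $w\in W$ and $p(U(t))\xi=w\xi$ in some
representation. The first coordinate of $\xi$ is annihilated by $p(t)-w$. Its
component in a $c$-block is zero if $p(c)\ne w$, and is annihilated by
$(t-c)^{n_c}$ if $p(c)=w$. Hence $\xi$ is the sum of the vectors
$\xi_c=e_c(t)\xi$ with $p(c)=w$, and $(t-c)^{n_c}\xi_c=0$. If $c$ is singular,
then $E_c\xi_c=\xi_c$, and $y\xi_c=-w\xi_c$ by (\ref{jets}). If $c$ is regular,
then $\xi_c$ lies in the first coordinate, $Y_2(t)\xi_c=0$, and
$y\xi_c=-wD_t(z_c)\xi_c=-w\xi_c$ by Lemma~\ref{room}(1).

Thus $(z_1,z_2,x)$ is a smoothing of $U(t)$. All our choices are continuous in
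$s>0$, and the proof is complete.
\end{proof}

\begin{corollary}
If $T\in B(H)$ and $p$ is a polynomial, then there is a compact operator $K$
such that $\|p(T+K)\|$ is the essential norm of $p(T)$.
\end{corollary}

Finally, we answer question (B).

\begin{theorem}\label{two}
Let
\[
p_1(z)=1-z^2(1-z^2),\qquad p_2(z)=1-z^2(1-z^2)(2z^4-1).
\]
The Calkin algebra of a separable infinite-dimensional Hilbert space contains an
element $t$ with $\|p_1(t)\|=\|p_2(t)\|=1$ such that every lift $T$ of $t$
satisfies $\|p_1(T)\|>1$ or $\|p_2(T)\|>1$.
\end{theorem}

\begin{proof}
Let $u=x+iy$, with $x,y$ self-adjoint, be the image of the unilateral shift in
the Calkin algebra. Put $r=(1-y_-/4)^{1/2}$ and
\[
t=\begin{pmatrix}0&y_+&0\\0&r&x+2\\0&0&-r\end{pmatrix}.
\]
We regard $t$ as a matrix function on the unit circle. Where $y\ge0$, it has the
distinct eigenvalues $0,1,-1$, so $p_1(t)=p_2(t)=1$. Where $y\le0$, we have
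$t^2=\diag(0,r^2,r^2)$ with $3/4\le r^2\le1$, and $p_1(r),p_2(r)\in[0,1]$. Hence
$\|p_1(t)\|=\|p_2(t)\|=1$, the spectrum of $t^2$ is $\{0\}\cup[3/4,1]$, and
\begin{equation}\label{ess}
t^2(1-t^2)=\tfrac14r^2y_-\diag(0,1,1).
\end{equation}

Suppose $T$ is a lift for which $p_1(T)$ and $p_2(T)$ are contractions. Put
$A=T^2(1-T^2)$ and $\nu(\xi)^2=\re\langle A\xi,\xi\rangle$. Since $1-A$ is a
contraction,
\[
\|A\xi\|^2\le2\nu(\xi)^2,\qquad\|A^*\xi\|^2\le2\nu(\xi)^2 .
\]
Since $1+A-2AT^4$ is a contraction,
\[
\nu(\xi)^2\le2\re\langle T^4\xi,A^*\xi\rangle .
\]
The spectrum of $T^2$ outside $\{0\}\cup[3/4,1]$ is countable. So $T^2$ has a
Riesz idempotent $E$ for some disk about $0$ of radius less than $1/5$. On the
range of $E$, the operator $R=T^2(1-T^2)^{-1}$ has spectral radius less than
$1/4$, and $T^4=AR$. For $\xi$ in that range, the inequalities above give
$\nu(\xi)\le4\nu(R\xi)$. Hence $\nu(\xi)\le4^j\nu(R^j\xi)\to0$, and so $AE=0$.

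Since $1-A$ is a contraction, $\ker A=\ker A^*$, and this space reduces $T$. Let
$q$ be the image under $\pi$ of the projection onto its orthogonal complement.
Then $q$ commutes with $t$, $q\pi(E)=0$, and $q\pi(A)=\pi(A)$. Let $e_{ij}$ be the
matrix units. From $te_{11}=0$ we get $\pi(E)e_{11}=e_{11}$, and so $qe_{11}=0$.
Thus $q=0\oplus q'$, where $(y_+\ \ 0)\,q'=0$ and $q'$ commutes with the lower
right $2\times2$ corner $t'$ of $t$.

The algebra $C^*(t')$ contains $r\oplus r=(t'^2)^{1/2}$. It therefore contains
\[
(t'+r)(t'+r)^*=\big(4r^2+(x+2)^2\big)e_{22},
\]
and hence $e_{22}$, $(x+2)e_{23}$ and $e_{23}$. It follows that
$q'=q_0\oplus q_0$, where $q_0$ is a projection that commutes with $x$. We have
$y_+q_0=0$, and $q_0y_-=y_-$ by (\ref{ess}). So $q_0$ commutes with $u$. For
$\tau>0$, the element $u+i\tau(1-2q_0)$ is normal and its imaginary part
$(1-2q_0)(|y|+\tau)$ is invertible. Hence $u$ is connected to $i(1-2q_0)$ through
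invertible elements. This is impossible, since $u$ has index $-1$ and
$i(1-2q_0)$ has index $0$.
\end{proof}

\begin{remark}
When $m$ is not countably cofinal, \cite[Thm. 4.11]{H} gives a positive answer
to (B). The obstruction in Theorem~\ref{two} is a Fredholm index, so that
theorem does not decide the analogue of (B) for uncountable, countably cofinal
$m$. We leave this case open.
\end{remark}

\end{document}
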